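\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\title{The Cusp Forms of an Arbitrary Discrete Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\pf}{\noindent{\it Proof.}\quad}
\newcommand{\epf}{\hspace*{\fill}$\Box$\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\GG}{\Gamma\backslash G}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{fact}[prop]{Fact}

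\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected semisimple Lie group with trivial center and without compact factors, and assume that $G$ has a compact Cartan subgroup. Let $\Gamma\subset G$ be any discrete subgroup. It may have torsion, infinite covolume and full limit set, and it need not be finitely generated. For a unitary representation $(\vp,V_\vp)$ of $\Gamma$ on a non-zero separable Hilbert space we denote by $L^2(\GG,\vp)$ the induced representation of $G$. We study the multiplicity
$$m(\lambda,\Gamma,\vp)\in\{0,1,2,\dots,\infty\}$$
of the discrete series representation $\pi_\lambda$ with Harish-Chandra parameter $\lambda$ in this space. The corresponding functions on $\GG$ will be called cusp forms.

A Fuchsian group has square-integrable automorphic forms of every large even weight, and they form a finite-dimensional space exactly if the group is a lattice. We ask whether this remains true for all discrete subgroups of $G$, and whether the meaning of ``large'' can be made independent of $\Gamma$. Theorem \ref{main} answers both questions affirmatively. Let $R(\lambda)$ be the minimum of $|\langle\lambda,\beta\rangle|$ over the non-compact roots $\beta$, and let $d_\lambda$ be the formal degree of $\pi_\lambda$. The theorem provides positive constants $R_0,C,a$, depending on $G$ only, such that
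\begin{equation}\label{intro}
m(\lambda,\Gamma,\vp)\ \ge\ \bigl(1-C R(\lambda)^{-a}\bigr)\,d_\lambda\,\vol(\GG)\,\dim V_\vp
\end{equation}
for all $\Gamma$, all $\vp$, and all $\lambda$ with $R(\lambda)\ge R_0$. The first factor on the right is positive, so the multiplicity is infinite whenever the volume is. Thus a single discrete series representation occurs for every discrete subgroup of $G$, and its multiplicity recognizes the lattices (Corollary \ref{crit}). Consequences for $L^2$-harmonic forms and pluricanonical forms are drawn in Corollary \ref{forms}.

Some lower bound on $R(\lambda)$ is necessary, as we show at the end of the paper. We do not determine the optimal one, and we do not prove a matching upper bound for the multiplicity.

Earlier results on these multiplicities concern
\begin{itemize}
\item torsion-free cocompact lattices, where $m(\lambda,\Gamma,1)=d_\lambda\vol(\GG)$ for sufficiently regular $\lambda$, by Langlands \cite{La66} and Hotta--Parthasarathy \cite{HoP},
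\item a fixed representation and suitable sequences of lattices, by DeGeorge--Wallach \cite{DW}, Savin \cite{Sa}, and Abert et al.\ \cite{seven},
\item Poincar\'e series, with non-vanishing conditions that depend on the group, by Mui\'c \cite{Mu} and, for quotients of semisimple symmetric spaces, by Kassel--Kobayashi \cite{KK},
\item infinitely generated Fuchsian groups, by Bers \cite{Be},
\item convex-cocompact groups of infinite covolume in rank one, by Mazzeo--Phillips \cite{MP} for differential forms on real hyperbolic manifolds, and by Bunke--Olbrich \cite{BO}, who obtain infinite multiplicity for the whole discrete series (with a restriction on the critical exponent for the Cayley plane).
\end{itemize}
If $G$ is simple of higher rank, then quotients of infinite volume contain arbitrarily large embedded balls by a theorem of Fraczyk--Gelander \cite{FG}. For such $G$ this already implies infinite multiplicity of the integrable discrete series (see Section \ref{final}). In rank one and for products the injectivity radius can be bounded, and there may be no domain of discontinuity at infinity. To our knowledge (\ref{intro}) is new in this generality, and so is its uniformity over all lattices.

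The proof has three steps. First, the Dirac inequality separates $\pi_\lambda$ from all other unitary representations containing its lowest $K$-type by a gap of size $R(\lambda)$ in the Casimir eigenvalue (Section \ref{gapsec}).

The second step is the central one. We show that the matrix coefficient of the lowest $K$-type has nearly all of its $L^2$-mass within distance $O(R(\lambda)^{-1/2})$ of $K$. A pointwise decay estimate in terms of $R(\lambda)$ would not suffice, since $d_\lambda$ need not be bounded in terms of $R(\lambda)$. Instead we tensor the matrix coefficient with the finite-dimensional representation $\fp$ of $K$ and project to $K$-types which do not occur in $\pi_\lambda$. The spectral gap then becomes a bound for the second moment (Sections \ref{algsec} and \ref{concsec}).

In the third step we cut off the matrix coefficient and push it down to $\GG$. This bounds the density of cusp forms from below on the thick part (Section \ref{pushsec}). The construction is modelled on the peak sections of complex geometry \cite{Ti}. That the thick part is always large is deduced in Section \ref{geosec} from an inequality of Gelander--Levit--Margulis \cite{GLM}.

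\section{Geometric preparations}\label{geosec}

Let $K\subset G$ be a maximal compact subgroup with Cartan decomposition $\fg=\fk\oplus\fp$. We equip $X=G/K$ with the metric given by the Killing form, and we set $o=eK$ and $r(g)=d(o,go)$. The Haar measure of $G$ is the product of the Riemannian measure of $X$ and the probability measure of $K$. Our assumptions imply that $G$ acts faithfully on $X$. Throughout the paper $C$ denotes positive constants which depend on $G$ only.

\begin{defi}
For $x\in X$ let $\iota(x):=\frac12\inf_{\gamma\in\Gamma\setminus\{e\}}d(x,\gamma x)$. The $\ve$-thick part of $\GG$ is
$$\Theta_\ve:=\{\Gamma g\mid \iota(go)\ge\ve\}\ .$$
\end{defi}

We need a second measure of thickness. Let $B_s\subset\fg$ be the ball of radius $s$ for a suitable norm, fix a small $s_0>0$, and put
$$I(\Gamma):=\sup\{s\le s_0\mid \Gamma\cap\exp B_s=\{e\}\}\ .$$

\begin{fact}[\cite{GLM}]\label{glm}
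There are a compactly supported probability measure $\mu$ on $G$ and constants $\delta>0$, $b>0$, $0<c<1$ such that every discrete subgroup $\Gamma\subset G$ satisfies
$$\int_G I(g^{-1}\Gamma g)^{-\delta}\,d\mu(g)\le c\,I(\Gamma)^{-\delta}+b\ .$$
\end{fact}

Set $W_s:=\{\Gamma g\mid I(g^{-1}\Gamma g)\ge s\}$. The first assertion of the next lemma is contained in \cite{GLM}. The second combines Foster's recurrence criterion with Kac's formula.

\begin{lem}\label{foster}
\begin{enumerate}
\item If $\vol(\GG)<\infty$, then the complement of $W_s$ has volume at most $Cs^\delta\vol(\GG)$.
\item There is $s_1>0$, depending on $G$ only, such that $\vol(\GG)=\infty$ implies $\vol(W_{s_1})=\infty$.
\end{enumerate}
\end{lem}
\pf
Let $u(\Gamma g):=I(g^{-1}\Gamma g)^{-\delta}$ and $Af(x):=\int f(xg)\,d\mu(g)$. The operator $A$ preserves integrals, and $Au\le cu+b$. For $N>0$ we obtain
$$\int\min(u,N)=\int A^j\min(u,N)\le\int\min\Bigl(c^ju+\frac b{1-c},N\Bigr)\ .$$
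If the volume is finite, then letting first $j$ and then $N$ tend to infinity gives $\int u\le\frac b{1-c}\vol(\GG)$. This implies 1.

Choose $s_1\le s_0$ such that $(1-c)s_1^{-\delta}\ge b+1$, and assume that $W:=W_{s_1}$ has finite volume. We consider the random walk $x_0,x_1,\dots$ with transition operator $A$. Outside $W$ we have $Au\le u-1$. Hence the walk started at $x\notin W$ reaches $W$ almost surely, in expected time at most $u(x)$. For $x\in W$ the first return time $\sigma\ge1$ therefore satisfies $\mathbf E_x\sigma\le1+Au(x)\le C$.

Let $\mathbf P$ be the $\sigma$-finite measure on paths for which $x_0$ is distributed by the volume. It is shift-invariant. The numbers $v_j:=\mathbf P(x_i\in W\mbox{ for some }0\le i\le j)$ are finite and increase to $\vol(\GG)$. By shift-invariance
$$v_j-v_{j-1}=\mathbf P(x_0\in W,\ x_1,\dots,x_j\notin W)\ .$$
Summation gives $\vol(\GG)=\int_W\mathbf E_x\sigma\,dx\le C\vol(W)<\infty$. This proves 2.
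\epf

A point of $W_s$ can still be close to a fixed point of an element of $\Gamma$. We now show that this is rare. Let $G=NAK$ be an Iwasawa decomposition with simple restricted roots $\alpha_i$. We use $\log n$ and the numbers $t_i=a^{\alpha_i}$ as coordinates of $nao\in X$. Fix a compact coordinate cube $Q\subset X$ centered at $o$.

\begin{lem}\label{remez}
There is $a_0>0$ such that for $I(\Gamma)\ge s$ and $\ve\le1$
$$\vol\{x\in Q\mid\iota(x)<\ve\}\le Cs^{-\dim G}(\ve/s)^{a_0}\ .$$
\end{lem}
\pf
Only elements $\gamma$ of a fixed compact set $D\subset G$ can move a point of $Q$ by less than $2$. By a packing argument $\sharp(\Gamma\cap D)\le Cs^{-\dim G}$. Using the Hilbert--Schmidt norm we define
$$p_\gamma(go):=\|\Ad(g^{-1}\gamma g)\|^2-\dim\fg\ .$$
By the Cartan decomposition $p_\gamma(x)$ is comparable to $d(x,\gamma x)^2$, uniformly for $\gamma\in D$ and $x\in Q$.

The continuous function $\gamma\mapsto\sup_{x\in Q}d(x,\gamma x)$ vanishes only at $e$. At $\gamma=\exp Y$ it equals $\sup_Q|Y^\sharp|+O(|Y|^2)$, where $Y^\sharp$ is the Killing field of $Y$, and $Y\mapsto\sup_Q|Y^\sharp|$ is a norm on $\fg$. It follows that $\sup_Qp_\gamma\ge s^2/C$ for $e\ne\gamma\in\Gamma\cap D$.

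After multiplication by a fixed monomial in the $t_i$, all $p_\gamma$ become polynomials whose degree is bounded by some $N_0$. Every such polynomial $p\neq0$ satisfies the Remez inequality \cite{BrG}
$$\vol\{x\in Q\mid |p(x)|\le t\sup\nolimits_Q|p|\}\le Ct^{1/N_0}\ .$$
Thus each $\gamma$ contributes a set of volume at most $C(\ve/s)^{2/N_0}$.
\epf

\begin{prop}\label{thick}
There are $a_1,\ve_0>0$, depending on $G$ only, with the following properties.
\begin{enumerate}
\item If $\vol(\GG)<\infty$, then $\vol(\Theta_\ve)\ge(1-C\ve^{a_1})\vol(\GG)$ for $\ve\le\ve_0$.
\item If $\vol(\GG)=\infty$, then $\vol(\Theta_{\ve_0})=\infty$.
\end{enumerate}
\end{prop}
\pf
Let $U\subset G$ be the preimage of $Q$. We use the right invariance of the volume and apply Lemma \ref{remez} to the conjugates of $\Gamma$:
\begin{align*}
\vol(\Theta_\ve)&=\frac1{\vol U}\int_{\GG}\vol\{g\in U\mid xg\in\Theta_\ve\}\,dx\\
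&\ge\bigl(1-Cs^{-\dim G}(\ve/s)^{a_0}\bigr)\vol(W_s)\ .
\end{align*}
Both assertions now follow from Lemma \ref{foster}. For the first take $s=\ve^{a_0/(\delta+a_0+\dim G)}$. For the second take $s=s_1$ and $\ve_0$ so small that the bracket is positive.
\epf

\section{Algebraic preparations}\label{algsec}

Let $T\subset K$ be a maximal torus. The roots of $T$ in $\fg_\C$ split into compact and non-compact ones, $\Delta=\Delta_c\cup\Delta_n$. A Harish-Chandra parameter $\lambda$ determines the positive system $\Delta^+=\{\alpha\mid\langle\lambda,\alpha\rangle>0\}$ and the half sums $\rho=\rho_c+\rho_n$. We write $V_\nu$ for the irreducible $\fk$-module of highest weight $\nu$ and put
$$R:=R(\lambda)=\min_{\beta\in\Delta_n^+}\langle\lambda,\beta\rangle\ ,\qquad\tau:=\lambda+\rho_n-\rho_c\ ,\qquad n:=\dim V_\tau\ .$$
The representation $(\pi_\lambda,H_\lambda)$ has infinitesimal character $\lambda$. It contains $V_\tau$ exactly once, and all its $K$-types arise from $\tau$ by adding positive roots (\cite{Kn}, Thm.~9.20).

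The weights of $\fp_\C$ are the non-compact roots, each of multiplicity one. Hence
$$V_\tau\otimes\fp_\C=V^+\oplus V^-\ ,$$
where $V^\pm$ is a multiplicity-free sum of modules $V_{\tau\pm\beta}$, $\beta\in\Delta_n^+$. No constituent of $V^-$ occurs in $\pi_\lambda$. Let $\Pi^\pm$ be the orthogonal projections onto $V^\pm$. Let $\fp^+$ be the sum of the root spaces of $\Delta_n^+$, and set $q:=\dim\fp^+=\frac12\dim X$.

\begin{lem}\label{dim}
We have $\dim V^+\le(1+o(1))\,nq$ as $R\to\infty$, uniformly in $\lambda$.
\end{lem}
\pf
It suffices to consider a sequence of parameters with $R\to\infty$ along which $\Delta^+$ is constant and, for each simple root $\alpha$, the number $\langle\lambda,\alpha\rangle$ is constant or tends to infinity. The simple roots of the first kind are compact. They define a Levi subalgebra $\fl\subset\fk_\C$ which preserves $\fp^+$. Let $V^\fl_\nu$ denote the irreducible $\fl$-module of highest weight $\nu$.

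By the tensor product formula of \cite{PRV}, $V_{\tau+\beta}$ occurs in $V_\tau\otimes\fp_\C$ if and only if $\tau+\beta$ is dominant and the root space of $\beta$ is annihilated by $\operatorname{ad}(e_\alpha)^{\langle\tau,\alpha^\vee\rangle+1}$ for all simple root vectors $e_\alpha$ of $\fk_\C$. The same formula for $\fl$ shows that $V^\fl_{\tau+\beta}$ then occurs in $V^\fl_\tau\otimes\fp^+$.

For every positive compact root $\alpha$ outside $\fl$ we have $\langle\tau+\rho_c,\alpha\rangle\to\infty$. Therefore Weyl's dimension formula gives
$$\frac{\dim V_{\tau+\beta}}{\dim V_\tau}=(1+o(1))\,\frac{\dim V^\fl_{\tau+\beta}}{\dim V^\fl_\tau}\ .$$
Summed over the constituents of $V^+$, the fractions on the right give at most $q$.
\epf

The projection $\Pi^-$ is the symbol of Schmid's differential operator, which is known to be elliptic far from the walls (see \cite{HoP}). We need an ellipticity constant that does not depend on $\lambda$.

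\begin{prop}\label{ell}
If $R$ is sufficiently large, then
$$|\Pi^-(v\otimes Y)|^2\ge\tfrac14|v|^2|Y|^2\qquad\mbox{for all }v\in V_\tau,\ Y\in\fp\ .$$
\end{prop}
\pf
Let $v_\tau$ be a unit highest weight vector, and let $P_0$ be the orthogonal projection onto $v_\tau\otimes\fp^+$. This subspace is stable under the Borel subalgebra of $\fk_\C$. If its projection to an irreducible constituent is non-zero, then that projection contains the highest weight vector. Comparing weights we see that $v_\tau\otimes\fp^+\subset V^+$.

Consider the $K$-invariant operator
$$J:=n\int_KkP_0k^{-1}\,dk\ .$$
Schur orthogonality on $V_\tau$ gives $0\le J\le1$. Furthermore, $J$ vanishes on $V^-$, and $\tr J=nq$. On a constituent $V_{\tau+\beta}\subset V^+$ it acts by a scalar $j_\beta\in[0,1]$. By Lemma \ref{dim}
$$\sum_\beta(1-j_\beta)\dim V_{\tau+\beta}=\dim V^+-nq=o(n)\ .$$
Since $\fp_\C$ is self-dual, $V_\tau$ occurs in $V_{\tau+\beta}\otimes\fp_\C$, so that $\dim V_{\tau+\beta}\ge n/2q$. Hence all $j_\beta$ tend to $1$, and $\Pi^+\le\frac32J$ for large $R$.

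Complex conjugation interchanges $\fp^+$ and its orthogonal complement. Thus for real $Y$ the $\fp^+$-component of $\Ad(k)^{-1}Y$ has squared norm $\frac12|Y|^2$. We obtain
$$(J(v\otimes Y),v\otimes Y)=\tfrac12|Y|^2\,n\int_K|(v,kv_\tau)|^2\,dk=\tfrac12|v|^2|Y|^2\ .$$
Consequently $|\Pi^+(v\otimes Y)|^2\le\frac34|v|^2|Y|^2$.
\epf

\section{The spectral gap}\label{gapsec}

Let $\Omega$ be the Casimir element of $G$, and let $S=S^+\oplus S^-$ be the spin module of $\fp$. The weights of $S$ are $\rho_n-\sum_{\beta\in B}\beta$, $B\subset\Delta_n^+$. Those of $S^+$ correspond to the subsets of even cardinality. By $\{\nu\}$ we denote the $\Delta_c^+$-dominant conjugate of a weight $\nu$ under the Weyl group of $K$.

\begin{fact}\label{dirac}
Let $(\pi,H)$ be an irreducible unitary representation of $G$.
\begin{enumerate}
\item {\rm(Parthasarathy's inequality, \cite{Pa}, \cite{VZ})} If $\pi$ contains $V_\nu$, then
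$$\pi(\Omega)+|\rho|^2\le|\{\nu-\rho_n\}+\rho_c|^2\ .$$
\item {\rm(\cite{HuP})} The Dirac operator interchanges the spaces $\Hom_\fk(V_{\lambda-\rho_c}\otimes S^\pm,H)$. If it has a non-trivial kernel on their sum, then $\pi$ has infinitesimal character $\lambda$.
\item {\rm(\cite{VZ}, Prop.~6.1)} If $\pi$ has infinitesimal character $\lambda$ and contains $V_\tau$, then $\pi\cong\pi_\lambda$.
\end{enumerate}
\end{fact}

The following use of these facts is standard. We include it in order to keep track of the uniformity.

\begin{lem}\label{gap}
Let $R$ be sufficiently large. If an irreducible unitary representation $\pi\not\cong\pi_\lambda$ contains $V_\tau$, then
$$\pi(\Omega)\le|\lambda|^2-|\rho|^2-R\ .$$
\end{lem}
\pf
The module $V_{\lambda-\rho_c}\otimes S^+$ contains $V_\tau$. By Fact \ref{dirac}, 2.\ and 3., $\pi$ must therefore contain a constituent $V_\nu$ of $V_{\lambda-\rho_c}\otimes S^-$. We have $\nu=\tau-\eta$, where $\eta$ is a non-empty sum of distinct roots in $\Delta_n^+$. Thus $\nu-\rho_n=\lambda-\rho_c-\eta$. The weight $\lambda-\rho_c$ is dominant, and the map $\{\cdot\}$ preserves norms and does not increase distances. It follows that
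\begin{align*}
|\{\nu-\rho_n\}+\rho_c|^2&\le|\lambda-\rho_c-\eta|^2+2\langle\lambda-\rho_c,\rho_c\rangle+|\rho_c|^2+C\\
&\le|\lambda|^2-2\langle\lambda,\eta\rangle+C\ \le\ |\lambda|^2-2R+C\ .
\end{align*}
Now apply Fact \ref{dirac}, 1.
\epf

From now on $R$ is so large that Proposition \ref{ell} and Lemma \ref{gap} hold. We identify $\Hom_K(V_\tau,L^2(\GG,\vp))$ with the space of square-integrable sections
$$f:G\to\Hom(V_\tau,V_\vp)\ ,\qquad f(\gamma gk)=\vp(\gamma)f(g)\tau(k)\ ,$$
where the values carry the Hilbert--Schmidt norm. On these sections
$$L:=|\lambda|^2-|\rho|^2-\Omega$$
differs from the Bochner Laplacian $\nabla^*\nabla$ by a constant. Let $P$ be the orthogonal projection onto its kernel. We decompose $L^2(\GG,\vp)$ into a direct integral of irreducibles. Lemma \ref{gap} shows that $\ker L$ corresponds to the $\pi_\lambda$-isotypic subspace. Hence $\dim\ker L=m(\lambda,\Gamma,\vp)$, and
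\begin{equation}\label{form}
(Lf,f)\ge R\,\|f-Pf\|^2
\end{equation}
for all smooth sections $f$ with compact support modulo $\Gamma$.

We shall also use the following identity on $X$, which is obtained by partial integration. If $f$ is smooth, $Lf=0$, and $h\in C_c^\infty(X)$ is real, then
\begin{equation}\label{ims}
(L(hf),hf)=\int_G|dh|^2\,|f|^2\,dg\ .
\end{equation}

\section{Concentration of the spherical function}\label{concsec}

Let $E:V_\tau\to H_\lambda$ be an isometric $K$-embedding, and set
$$\Phi(g):=E^*\pi_\lambda(g)E\ .$$
Then $\Phi(k_1gk_2)=\tau(k_1)\Phi(g)\tau(k_2)$. We regard $\Phi$ as a section for the trivial group $\Gamma$ with coefficient space $V_\tau$. It satisfies $L\Phi=0$. By the Schur orthogonality relations
$$d\omega:=\frac{d_\lambda}{n^2}\,|\Phi(g)|^2\,dg$$
is a bi-$K$-invariant probability measure on $G$.

\begin{prop}\label{conc}
We have $\int_Gr^2\,d\omega\le C/R$.
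\end{prop}
\pf
Let $\log:X\to\fp$ be the inverse of the exponential map at $o$. It is $K$-equivariant, and it is $1$-Lipschitz since $X$ has non-positive curvature. Fix a smooth function $\chi_0:[0,\infty)\to[0,1]$ which equals $1$ on $[0,\frac12]$ and has support in $[0,1)$. For $t>0$ we define
$$h_t:=\chi_0(r/t)\log\in C_c^\infty(X,\fp)\ .$$
Then $|dh_t|\le C$, independently of $t$. Consider the sections
$$\Psi^\pm(g):=\Pi^\pm\circ\bigl(\Phi(g)\otimes h_t(go)\bigr)\in\Hom(V_\tau,V^\pm)\ .$$
The projections $\Pi^\pm$ act on the coefficient space and hence commute with $L$. Applying (\ref{ims}) to the components of $h_t$ we find
$$(L\Psi^+,\Psi^+)+(L\Psi^-,\Psi^-)=\int_G|dh_t|^2|\Phi|^2\,dg\le C\|\Phi\|^2\ .$$
Both terms on the left are non-negative by (\ref{form}).

We claim that $P\Psi^-=0$. Indeed, the $\pi_\lambda$-isotypic subspace of $L^2(G)$ is the closed span of the functions $g\mapsto(\pi_\lambda(g)v,w)$. Under $g\mapsto kg$ these transform by matrix coefficients of $K$-types of $\pi_\lambda$. On the other hand $\Psi^-(kg)=k\,\Psi^-(g)$, so that the entries of $\Psi^-$ transform by matrix coefficients of $V^-$. Since $V^-$ and $\pi_\lambda$ have no $K$-type in common, the claim follows.

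Proposition \ref{ell} and (\ref{form}) now yield
$$\frac R4\int_G|h_t|^2|\Phi|^2\,dg\le R\,\|\Psi^-\|^2\le(L\Psi^-,\Psi^-)\le C\|\Phi\|^2\ .$$
We let $t\to\infty$ and apply Fatou's lemma.
\epf

\section{Push-down and the density of cusp forms}\label{pushsec}

We return to arbitrary $\Gamma$ and $\vp$. The elements of $\ker L$ are smooth by elliptic regularity.

\begin{defi}
Let $\{f_j\}$ be an orthonormal basis of $\ker L$. The density of cusp forms is the function
$$\mathcal B(\Gamma g):=\sum_j|f_j(g)|^2\in[0,\infty]\ .$$
\end{defi}

It does not depend on the basis, and
\begin{equation}\label{trace}
\int_{\GG}\mathcal B=m(\lambda,\Gamma,\vp)\ .
\end{equation}

Let $A\in\Hom(V_\tau,V_\vp)$, and let $h\in C_c(G)$ be real and bi-$K$-invariant. Averaging over left translations by $K$ we obtain
\begin{equation}\label{schur}
\int_Gh\,|A\Phi|^2\,dg=\frac n{d_\lambda}\,\omega(h)\,|A|^2\ ,\qquad\omega(h):=\int_Gh\,d\omega\ .
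\end{equation}
The same averaging gives a mean value formula for cusp forms.

\begin{lem}\label{mean}
For $f\in\ker L$ we have
$$\int_Gh(g)\,(f(g),A\Phi(g))\,dg=\frac n{d_\lambda}\,\omega(h)\,(f(e),A)\ .$$
\end{lem}
\pf
The section $f$ comes from a $G$-map $H_\lambda\to L^2(\GG,\vp)$. Composing this map with evaluation at $e$ we obtain a continuous linear map $\ell$ from the smooth vectors of $H_\lambda$ to $V_\vp$ such that $f(g)=\ell\,\pi_\lambda(g)E$. Since $V_\tau$ occurs once in $H_\lambda$, every linear map $M:V_\tau\to H_\lambda$ satisfies
$$\int_K\pi_\lambda(k)M\tau(k)^{-1}\,dk=\frac{\tr(E^*M)}n\,E\ .$$
We take $M=\pi_\lambda(g)E\,\Phi(g)^*$, whose range consists of smooth vectors, and apply $\ell$. This gives
$$\int_Kf(kg)\Phi(kg)^*\,dk=\frac{|\Phi(g)|^2}n\,f(e)\ .$$
It remains to pair with $A$ and to integrate against $h$.
\epf

\begin{prop}\label{local}
There is a constant $C_1$, depending on $G$ only, such that for $R\ve^2>C_1$
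$$\mathcal B\ge\Bigl(1-\frac{C_1}{R\ve^2}\Bigr)\,d_\lambda\dim V_\vp\qquad\mbox{on }\Theta_\ve\ .$$
\end{prop}
\pf
After conjugating $\Gamma$ we can assume that the point in question is $\Gamma e$. Put $\chi:=\chi_0(r/\ve)$ and
$$\psi_A(g):=\sum_{\gamma\in\Gamma}\chi(\gamma g)\,\vp(\gamma)^{-1}A\,\Phi(\gamma g)\ .$$
This is a smooth section with compact support modulo $\Gamma$. Since $\iota(o)\ge\ve$, the summands have disjoint supports. Therefore (\ref{schur}) and (\ref{ims}) give
$$\|\psi_A\|^2=\frac n{d_\lambda}\,\omega(\chi^2)\,|A|^2\ ,\qquad(L\psi_A,\psi_A)=\frac n{d_\lambda}\,\omega(|d\chi|^2)\,|A|^2\ .$$
We have $|d\chi|\le C/\ve$, and $\omega(\chi^2)\ge1-C/(R\ve^2)$ by Proposition \ref{conc}. Using (\ref{form}) we conclude that
\begin{equation}\label{low}
\|P\psi_A\|^2\ge\|\psi_A\|^2-\frac1R(L\psi_A,\psi_A)\ge\Bigl(1-\frac{C_1}{R\ve^2}\Bigr)\frac n{d_\lambda}\,|A|^2\ .
\end{equation}
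On the other hand, we can unfold $(f_j,\psi_A)$ to an integral over $G$ and evaluate it by Lemma \ref{mean}. Since $\omega(\chi)\le1$, we get
\begin{equation}\label{up}
\|P\psi_A\|^2=\sum_j|(f_j,\psi_A)|^2\le\frac{n^2}{d_\lambda^2}\sum_j|(f_j(e),A)|^2\ .
\end{equation}
Now combine (\ref{low}) with (\ref{up}) and sum over an orthonormal basis of $\Hom(V_\tau,V_\vp)$. Such a basis has $n\dim V_\vp$ elements.
\epf

\section{The multiplicity theorem and its consequences}\label{final}

\begin{theorem}\label{main}
Let $G$ be a connected semisimple Lie group with trivial center, without compact factors, and with a compact Cartan subgroup. There are constants $R_0,C,a>0$ with $CR_0^{-a}<1$ such that the following holds. For every discrete subgroup $\Gamma\subset G$, every non-zero separable unitary representation $\vp$ of $\Gamma$, and every discrete series representation $\pi_\lambda$ with $R(\lambda)\ge R_0$ we have
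$$m(\lambda,\Gamma,\vp)\ge\bigl(1-CR(\lambda)^{-a}\bigr)\,d_\lambda\,\vol(\GG)\,\dim V_\vp\ .$$
In particular, $\pi_\lambda$ is a subrepresentation of $L^2(\GG,\vp)$. It occurs with infinite multiplicity if $\Gamma$ has infinite covolume.
\end{theorem}
\pf
By (\ref{trace}) and Proposition \ref{local} we have for $R\ve^2>C_1$
$$m(\lambda,\Gamma,\vp)\ge\Bigl(1-\frac{C_1}{R\ve^2}\Bigr)\,d_\lambda\,\vol(\Theta_\ve)\,\dim V_\vp\ .$$
Take $\ve=R^{-1/4}$. If $R_0$ is large, then $\ve\le\ve_0$ and $R\ve^2>C_1$. Proposition \ref{thick} gives the assertion with $a=\min(\frac12,\frac{a_1}4)$, both for finite and for infinite volume.
\epf

\begin{cor}\label{crit}
Fix $\lambda$ with $R(\lambda)\ge R_0$. A discrete subgroup $\Gamma\subset G$ is a lattice if and only if $\pi_\lambda$ has finite multiplicity in $L^2(\GG)$.
\end{cor}
\pf
For lattices the discrete spectrum has finite multiplicities (\cite{La76}, \cite{BoG}). The converse is Theorem \ref{main}.
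\epf

\begin{cor}\label{forms}
Let $\Gamma\subset G$ be discrete, and consider the orbifold $Y=\Gamma\backslash X$. Each of the following spaces is non-zero, and it is infinite-dimensional if $\vol(Y)=\infty$:
\begin{enumerate}
\item the space of $L^2$-harmonic forms of degree $\frac12\dim X$ on $Y$ with coefficients in an irreducible finite-dimensional representation $F$ of $G$, provided that $F^*$ has infinitesimal character $\lambda$ with $R(\lambda)\ge R_0$,
\item for Hermitian $X$, the space of $L^2$-holomorphic sections of the $l$-th power of the canonical bundle of $Y$, provided that $l\ge l_0$. Here $l_0$ depends on $X$ only.
\end{enumerate}
\end{cor}
\pf
We have $\Hom_K(\Lambda^q\fp,H_\lambda\otimes F)\ne0$. By Kuga's lemma each copy of $\pi_\lambda$ in $L^2(\GG)$ contributes an $L^2$-harmonic $q$-form (\cite{BW}, Ch.~II). This gives 1. For 2.\ choose the holomorphic positive system and $\lambda=\rho+2(l-1)\rho_n$. Then $\tau=2l\rho_n$, and the lowest $K$-type of each copy of $\pi_\lambda$ is an $L^2$-holomorphic $l$-canonical form. The number $R(\lambda)$ grows linearly with $l$.
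\epf

Three comments may clarify the scope of Theorem \ref{main}.
\begin{itemize}
\item The leading term cannot be improved, since $m(\lambda,\Gamma,1)=d_\lambda\vol(\GG)$ for torsion-free cocompact lattices and integrable $\pi_\lambda$ \cite{La66}.

\item The hypothesis on $R(\lambda)$ cannot be dropped. Let $\Gamma\subset PSL(2,\R)$ uniformize $\C\setminus\Z$, a surface of infinite area. The multiplicity of the holomorphic discrete series of weight two is the dimension of the space of $L^2$-holomorphic $1$-forms. Such a form extends across the punctures to $f(z)\,dz$ with $f$ entire and square-integrable on $\C$. Hence the multiplicity is zero.

\item For simple $G$ of real rank at least two and infinite covolume, the qualitative statement holds for every discrete series representation $\pi$ which is isolated in the unitary dual, in particular for the integrable ones. This is a consequence of \cite{FG}. Indeed, there is a projection $p\in C^*(G)$ of rank one in $\pi$ which vanishes in all other irreducible representations. Approximate $p$, and a unit vector of $L^2(G)$ fixed by $p$, by compactly supported functions. Transplanting the latter to large embedded balls gives unit vectors $\xi_i\in L^2(\GG)$ with disjoint supports and $\|p\xi_i\|\ge\frac12$. Thus $p$ has infinite rank. We do not know whether integrability suffices in rank one.
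\end{itemize}

\end{document}
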